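\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\SH}{\operatorname{\mathit{SH}}}
\newcommand{\HW}{\operatorname{\mathit{HW}}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\iso}{\cong}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{property}[thm]{Property}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Regrading]{Altering symplectic four-manifolds\\ by regrading}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{A short review}
How many Liouville structures can a given open four-manifold carry? In higher dimensions, the corresponding question has a very satisfactory answer. Following the first nonstandard structures on Euclidean space, due to Seidel--Smith \cite{seidel-smith} and McLean \cite{mclean}, Abouzaid and Seidel \cite{as} found infinitely many finite type structures on every smooth affine variety of real dimension $\geq 6$. They also found uncountably many structures of infinite type on $\bR^{2n}$, for $n \geq 6$, a result obtained independently by McLean. Their method has since been refined in several directions \cite{murphy-siegel, lazarev, lazarev-sylvan}. All this work depends on having enough room, either for $h$-principles to apply or for two-handles to be subcritical, and it leaves out real dimension four.

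In that dimension, the first things one encounters are uniqueness theorems. By work of Gromov \cite{gromov} and Eliashberg \cite{eliashberg}, a finite type Stein structure on $\bR^4$ is standard (see \cite[Chapter 16]{ce}). Gompf \cite{gompf} constructed uncountably many Stein surfaces homeomorphic to $\bR^4$, but what tells them apart is their differentiable structure. If that is fixed, Stein structures can often be distinguished by their first Chern classes \cite{lisca-matic}, and on some compact contractible manifolds, by the Heegaard Floer invariants of their boundaries \cite{kou}. As far as we know, no contractible four-manifold has been shown to carry infinitely many Liouville structures that are pairwise non-symplectomorphic.

\subsection{Infinite type Liouville manifolds}
It turns out that rigidity breaks down completely once infinitely many handles are allowed, already for the simplest homeomorphism type.

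\begin{theorem} \label{th:1}
There is a smooth manifold $R$, homeomorphic to $\bR^4$, which carries Weinstein structures $R_A$ indexed by the subsets $A \subset \{1,2,\dots\}$, with the following property. If $R_A$ embeds symplectically into $R_B$, then $A \subset B$. Moreover, no $R_A$ embeds symplectically into the standard $\bR^4$.
\end{theorem}

In particular, one smooth contractible four-manifold has continuum many pairwise non-symplectomorphic Liouville structures. By taking an antichain of subsets, one gets continuum many such that none embeds into any other.

Every Weinstein structure is homotopic to one that comes from a Stein structure, and homotopic Weinstein manifolds are symplectomorphic \cite[Chapters 11 and 13]{ce}. Hence:

\begin{corollary} \label{th:stein}
The manifold $R$ carries continuum many Stein complex structures, no two of which can be related by diffeomorphisms and Stein homotopies.
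\end{corollary}

Theorem \ref{th:1} is the case $X = \bR^4$ of a more general statement, which applies for instance to cotangent bundles of closed orientable surfaces, and to all smooth algebraic surfaces in $\bC^3$.

\begin{theorem} \label{th:2}
Let $X$ be a connected four-dimensional Weinstein manifold of finite type, with $c_1(X) = 0$. Then there is a smooth manifold $\tilde{X}$, homeomorphic to $X$, which carries Weinstein structures $\tilde{X}_A$ for all $A \subset \{1,2,\dots\}$, such that the following holds. All $\tilde{X}_A$ have vanishing first Chern class, and they are almost symplectomorphic to each other. If $\tilde{X}_A$ embeds symplectically into $\tilde{X}_B$, then $A \subset B$. No $\tilde{X}_A$ embeds symplectically into the standard $\bR^4$.
\end{theorem}

\subsection{Finite type manifolds, and standard $\bR^4$}
A truncated version of the construction gives a four-dimensional counterpart of the bounded complexity statement in \cite[Corollary 1.5]{as}, with arbitrarily large finite families in place of infinite ones.

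\begin{theorem} \label{th:3}
For each $N$, there is a compact contractible smooth four-manifold with $N$ Weinstein domain structures whose completions are pairwise non-symplectomorphic. The number of critical points of these structures is bounded independently of $N$.
\end{theorem}

We should be clear about what is not achieved here. The manifold $R$ is built from Casson handles, and we do not expect it to be diffeomorphic to $\bR^4$. Whether the standard smooth $\bR^4$ has a nonstandard Liouville structure remains open. Towards that question, we only have the following restriction, which extends the finite type uniqueness theorem, and explains why our examples have to be exhausted by domains with nonzero first Betti number.

\begin{theorem} \label{th:4}
Let $X$ be a Weinstein manifold homeomorphic to $\bR^4$. Every connected regular sublevel set $W \subset X$ with $b_1(W) = 0$ is deformation equivalent to the standard ball. If $X$ is exhausted by such sublevel sets, it is symplectomorphic to the standard $\bR^4$.
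\end{theorem}

\subsection{The method and its sources}
We start with the complement $T$ of the cuspidal curve in $\bC^2$. It has a $\bZ$-indexed family of gradings, and we show that its symplectic cohomology is periodic, with a period that depends on the grading. If $T$ lies inside a contractible Liouville manifold, one of the gradings is singled out. The first homology of $T$ is killed by a two-handle, and the choice of zigzags on that handle decides which grading that is. Zigzags have no effect on the smooth topology, and they prevent the handle from contributing to symplectic cohomology. Casson handles supply as many zigzags as one wants.

Several ingredients are borrowed. Using the complement of a weighted homogeneous hypersurface as the source of nonzero symplectic cohomology is McLean's idea \cite{mclean}, and the Lagrangian submanifold in Section \ref{subsec:lower} is the one from \cite[Section 4.1]{as}. The invertible element is a version of Seidel's \cite{seidel97}, in the open setting of \cite{ritter14, ritter16, merry-uljarevic}; see also \cite{xie-li}. Varying zigzags on a fixed handlebody goes back to \cite{lisca-matic}, and Stein Casson handles to \cite{gompf}. The plan of encoding an arbitrary set of primes in an infinite boundary connect sum follows \cite{as}, except that our primes are periods, not characteristics of coefficient fields. The proof of Theorem \ref{th:4} adapts an argument of Gordon \cite{gordon}; compare \cite{dlvw}.

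\section{Concepts and tools}

\subsection{Gradings and rotation numbers\label{subsec:rot}}
Our terminology for Liouville and Weinstein domains and manifolds, and for almost symplectomorphisms, is that of \cite[Section 2]{as}. From now on, all of them are four-dimensional. By a \emph{grading} of such a manifold $W$, we mean a homotopy class of trivializations of its canonical bundle. Gradings exist if and only if $c_1(W) = 0$, and they then form a torsor over $H^1(W;\bZ)$.

A grading assigns a rotation number to each oriented Legendrian knot $\Lambda \subset \partial W$. Changing the grading by a class $c \in H^1(W;\bZ)$ changes that number by $\pm\langle c,[\Lambda] \rangle$. We write $S_\pm\Lambda$ for the two stabilizations of $\Lambda$, obtained by adding a small zigzag. Stabilization lowers the contact framing by one, and changes the rotation number by $\pm 1$. A Weinstein two-handle attached along $\Lambda$ has smooth framing one less than the contact framing. A grading of $W$ extends over that handle if and only if the rotation number of $\Lambda$ is zero \cite[Section 2]{gompf}.

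\subsection{Symplectic cohomology}
Throughout, Floer theory has coefficients in $\bF_2$, and includes orbits in all free homotopy classes. For a graded Liouville domain $W$, the symplectic cohomology $\SH^*(W)$ is a unital commutative $\bZ$-graded ring, invariant under deformations. If $L \subset W$ is a graded exact Lagrangian submanifold with Legendrian boundary, its wrapped Floer cohomology $\HW^*(L,L)$ is a unital graded module over that ring \cite{ritter13}. We need two further properties.

\begin{property}[\cite{viterbo, mclean, ritter13}] \label{th:restriction}
Let $\iota: U \rightarrow W$ be an embedding of graded Liouville domains, such that $\iota^*\lambda_W - \lambda_U$ is exact and the gradings correspond. Then there is a restriction map $\SH^*(W) \rightarrow \SH^*(U)$, which is a homomorphism of unital graded rings.
\end{property}

\begin{property} \label{th:handles}
Let $W$ be obtained from a possibly disconnected Weinstein domain $U$ by attaching a one-handle, or a two-handle along a stabilized Legendrian knot. Then restriction $\SH^*(W) \rightarrow \SH^*(U)$ is an isomorphism.
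\end{property}

For one-handles, this is Cieliebak's theorem \cite{cieliebak}. For a two-handle attached along $\Lambda$, it is a standard consequence of the surgery exact triangle \cite[Theorem 5.6]{bee}. That triangle contains the transfer map, and its third term $LH^{\mathit{Ho}}(\Lambda)$ is built from the Chekanov--Eliashberg algebra of $\Lambda$. If $\Lambda$ is stabilized, one can shrink the zigzag so that it contributes a Reeb chord which is shorter than all other chords and closed orbits. As in \cite{chekanov}, the differential of that chord is $1$. The algebra is therefore acyclic, and then so is $LH^{\mathit{Ho}}(\Lambda)$ \cite[Section 2.7]{as}. The use of coefficient fields of positive characteristic in the surgery formula is discussed in \cite[Section 2.8]{as}.

The degrees of the homogeneous invertible elements of $\SH^*(W)$ form a subgroup of $\bZ$. Its nonnegative generator will be called the \emph{period} of $W$, and denoted by $\per(W)$. If $\SH^*(W) = 0$, the period is $1$. Since unital ring homomorphisms preserve invertibility, we get:

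\begin{lemma} \label{th:period}
In the situation of Property \ref{th:restriction}, $\per(U)$ divides $\per(W)$. In the situation of Property \ref{th:handles}, $\per(W)$ is the least common multiple of the periods of the components of $U$. \qed
\end{lemma}

\subsection{Kinky handles\label{subsec:kinky}}
A \emph{kinky handle} is a smooth two-handle with a positive number of self-plumbings, called kinks \cite{casson}. Like an ordinary two-handle, it is attached along a framed knot, and that knot bounds an immersed disc in it. For each kink, there is a distinguished framed circle in the new boundary, which we call a \emph{tip}. A \emph{Casson handle} is constructed by starting with a kinky handle, attaching further kinky handles along all its tips, and repeating this indefinitely. At the end, one removes all of the boundary except for the interior of the original attaching region. The numbers of kinks are arbitrary.

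\begin{property}[Freedman {\cite[Theorem 1.1]{freedman}}] \label{th:freedman}
Every Casson handle is homeomorphic to the open two-handle $D^2 \times \bR^2$, compatibly with the framed attaching circles.
\end{property}

All our kinks will be positive. Let $W$ be a Weinstein domain, and $K \subset \partial W$ a Legendrian knot, equipped with the framing that exceeds the contact framing by $f \in \bZ$. Gompf's Legendrian description of kinky handles \cite[proof of Theorem 3.1]{gompf} says the following. Attaching a kinky handle with $j$ positive kinks along $K$ is the same as attaching $j$ one-handles, followed by a two-handle along a Legendrian knot $K_j$. This knot is the connected sum of $K$ with $j$ Whitehead curves, one passing through each of the new one-handles. Each Whitehead curve is nullhomologous, has Thurston--Bennequin number $1$, and has rotation number $0$. Hence $K_j$ has the same rotation number as $K$, for any grading, and the framing required for the two-handle exceeds the contact framing of $K_j$ by $f-2j$. Comparing this with Section \ref{subsec:rot} yields:

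\begin{lemma} \label{th:kinky}
Suppose that $m = 2j-f-1$ is positive, and write $m = m_+ + m_-$ with $m_\pm \geq 0$. Attach $j$ Weinstein one-handles to $W$, and then a Weinstein two-handle along $S_+^{m_+}S_-^{m_-}K_j$. As a smooth manifold containing $W$, the result is $W$ with a kinky handle attached along the framed knot $K$, independently of $m_\pm$. The restriction map from its symplectic cohomology to that of $W$ is an isomorphism. \qed
\end{lemma}

Any framed link in $\partial W$ is smoothly isotopic to a Legendrian one. The lemma therefore applies to all its components, provided that the numbers of kinks are large enough. The one-handles and zigzags can be placed in disjoint small balls, so the components do not interfere with each other.

\section{The periods of a mapping torus}

\subsection{The complement of the cuspidal curve\label{subsec:cusp}}
Let $p(a,b) = a^2 - b^3$. The curve $F = \{\alpha^2 - \beta^3 = 1\} \subset \bC^2$ is a once-punctured elliptic curve, with an automorphism of order six,
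\begin{equation}
\phi(\alpha,\beta) = (-\alpha, e^{2\pi i/3}\beta).
\end{equation}
We parametrize the complement of $p^{-1}(0)$ by
\begin{equation} \label{eq:coordinates}
(a,b) = (\tau^3\alpha,\tau^2\beta), \qquad \tau = e^{(s+2\pi i\theta)/6}, \qquad y = (\alpha,\beta) \in F,\;\; s,\theta \in \bR.
\end{equation}
Then $p(a,b) = e^{s+2\pi i\theta}$, and
\begin{equation} \label{eq:torus}
\bC^2 \setminus p^{-1}(0) \iso (F \times \bR \times \bR)/\!\sim, \qquad (y,s,\theta+1) \sim (\phi(y),s,\theta).
\end{equation}
The function $|\alpha|^2 + |\beta|^2 + s^2/4\pi$ descends to an exhausting strictly plurisubharmonic function on \eqref{eq:torus}. The associated Liouville form is
\begin{equation}
\lambda = \lambda_F + s\,d\theta,
\end{equation}
where $\lambda_F$ is the $\phi$-invariant Liouville form obtained from $|\alpha|^2+|\beta|^2$. Take a large sublevel set $F_0 \subset F$ of the last-mentioned function, and a large $S>0$. Define $T$ to be the subset of \eqref{eq:torus} where $y \in F_0$ and $|s| \leq S$, with its corners rounded off in a way which is independent of $\theta$. This is a Liouville domain. It is deformation equivalent to a large sublevel set of the plurisubharmonic function, hence to a Weinstein domain. When attaching handles, we use that Weinstein domain, without changing the notation.

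The weighted scaling action of $\bR^+$ identifies $\{|p| = 1\}$ with the complement of the trefoil knot $S^3 \cap p^{-1}(0)$. Hence $T$ is diffeomorphic to $M \times [-S,S]$, where $M$ is the exterior of that knot. In particular, $T$ has the homology of a circle, and $d\theta$ generates $H^1(T;\bZ)$. Let
\begin{equation} \label{eq:meridian}
K \subset \partial M \times \{0\} \subset \partial T
\end{equation}
be a meridian, framed by the torus $\partial M \times \{0\}$. It generates $H_1(T)$, and normally generates $\pi_1(T)$. Attaching a smooth two-handle to $T$ along $K$ yields $D^3 \times [-S,S]$, which is a four-ball.

The gradings of $T$ are represented, without repetition, by the holomorphic volume forms
\begin{equation}
\Omega_k = p^{-k}\, da \wedge db, \qquad k \in \bZ.
\end{equation}
We write $T[k]$ for $T$ with the grading $\Omega_k$. The rest of this section is devoted to the following computation.

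\begin{proposition} \label{th:periods}
The period of $T[k]$ divides $2(6k-5)$, and is at least $|6k-5|/4$. Moreover, $\SH^*(T[k]) \neq 0$. In particular, if $\ell = 6k-5$ is a prime $\geq 11$, the period is either $\ell$ or $2\ell$.
\end{proposition}

\subsection{An invertible element}
There is a circle action on $T$,
\begin{equation} \label{eq:action}
g_t(y,s,\theta) = (y,s,\theta+6t), \qquad t \in \bR/\bZ.
\end{equation}
In the original coordinates, it has weights $(3,2)$. Therefore
\begin{equation} \label{eq:weight}
g_t^*\Omega_k = e^{2\pi i(5-6k)t}\,\Omega_k.
\end{equation}
The action preserves $\lambda$, so it extends to the completion of $T$, and is Hamiltonian. Let $r$ be the radial coordinate on the cone. There, the moment map $\mu$ is the product of $r$ and a Reeb-invariant function on $\partial T$. Symplectic cohomology can be computed from any cofinal family of Hamiltonians which have that form at infinity; see \cite{ritter16}, or \cite{merry-uljarevic} for a more general statement.

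\begin{lemma} \label{th:unit}
$\SH^*(T[k])$ contains an invertible element of degree $2(6k-5)$.
\end{lemma}

\begin{proof}
We follow the argument from \cite{seidel97, ritter14}. The transformation $x(t) \mapsto g_t(x(t))$ of the free loop space identifies the Floer complex of a pair $(H_t,J_t)$ with that of $(\mu + H_t \circ g_t^{-1}, (g_t)_*J_t)$. By \eqref{eq:weight}, it shifts all degrees by the same amount $\pm 2(6k-5)$. It commutes with continuation maps. It also preserves cofinality, because $\mu/r$ is bounded on the cone. In the limit, we get a linear automorphism $\Sigma$ of $\SH^*(T[k])$ of degree $\pm 2(6k-5)$.

On the pair-of-pants $P$, choose a map $\rho: P \rightarrow \bR/\bZ$ which is the angular coordinate on the first input end and on the output end, and which is zero on the second input end. The transformation $u(z) \mapsto g_{\rho(z)}(u(z))$ does not change the radial coordinate. It identifies the moduli spaces defining the product with those for another choice of Floer data, in which the first input and the output have been transformed as above. Hence
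\begin{equation}
\Sigma(x \cdot x') = \Sigma(x) \cdot x'.
\end{equation}
This shows that $\Sigma$ is multiplication by $\Sigma(1)$. Since $\Sigma$ is onto, $\Sigma(1)$ is invertible. Either that element or its inverse has the stated degree.
\end{proof}

\subsection{A lower bound\label{subsec:lower}}
The projection $\beta: F \rightarrow \bC$ is a double cover, branched over the three roots of $1+\beta^3$. Let $\gamma \subset F$ be the preimage of the straight segment which joins two of those roots. It is a nonseparating simple closed curve. We may assume that $\gamma$ and its images under powers of $\phi$ lie in the interior of $F_0$, away from the region affected by rounding corners.

The covering involution $\phi^3$ preserves $\lambda_F$, and reverses the orientation of $\gamma$. Hence $\gamma$ is exact. The curves $\phi(\gamma)$ and $\phi^2(\gamma)$ lie over the other two sides of the triangle formed by the roots. Each of them meets $\gamma$ at one branch point, and does so transversely, since the sides of the triangle have different directions. To summarize,
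\begin{equation} \label{eq:intersections}
\gamma \cap \phi^{j}(\gamma) = \begin{cases} \gamma & \text{if $3$ divides $j$,} \\ \text{one transverse point} & \text{otherwise.} \end{cases}
\end{equation}

Consider the Lagrangian annulus
\begin{equation}
L = \gamma \times [-S,S] \times \{0\} \subset T.
\end{equation}
In the coordinates \eqref{eq:coordinates}, one has $da \wedge db = -3\tau^4\,(d\beta/\alpha) \wedge d\tau$. The functions $\tau$ and $p$ are real along $L$. The form $d\beta/\alpha$ is translation-invariant on the compactified elliptic curve, so its phase along an essential simple closed curve has winding number zero. It follows that $L$ has vanishing Maslov class with respect to each $\Omega_k$, and we equip it with a grading.

To make $\partial L$ Legendrian, choose a function $\kappa$, compactly supported in the interior of $F_0$ and away from the rounded corners, with $d\kappa|\gamma = \lambda_F|\gamma$. Choose also a cutoff function $\eta(\theta)$, supported in a small neighbourhood of $0$ and equal to $1$ close to that point. Then
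\begin{equation} \label{eq:modified}
\lambda' = \lambda - d(\eta(\theta)\kappa(y))
\end{equation}
vanishes on $L$. The Liouville vector fields of $\lambda$ and $\lambda'$ differ by a vector field which does not depend on $s$, and which vanishes near $\partial F_0$. For large $S$, linear interpolation between the two forms is therefore a deformation of Liouville domains. We use $\lambda'$ for the next statement.

\begin{lemma} \label{th:density}
$\HW^*(L,L) \neq 0$. Moreover, for each $k$ there is a constant $C$ such that in $T[k]$,
\begin{equation} \label{eq:density}
\sum_{|i| \leq N} \dim \HW^i(L,L) \leq \frac{8N}{|6k-5|} + C \quad \text{for all $N \geq 0$.}
\end{equation}
\end{lemma}

\begin{proof}
On the boundary faces $\{s = \pm S\}$, the Reeb vector field is a positive multiple of $\pm\partial_\theta$. A Reeb trajectory that starts at $(y,\pm S,0) \in \partial L$ remains in that face, and returns to $\{\theta = 0\}$ at the points $(\phi^j(y),\pm S,0)$, for $\pm j > 0$. Thus, the Reeb chords of $\partial L$ correspond to pairs consisting of an integer $j \neq 0$ and a point of $\gamma \cap \phi^{-j}(\gamma)$. Here, $j$ is the integral of $d\theta$ along the chord.

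That integral is preserved by the Floer differential and by continuation maps, hence splits $\HW^*(L,L)$ into a direct sum. No Reeb chords contribute to the summand with $j = 0$. That summand is therefore $H^*(L;\bF_2) \neq 0$.

By \eqref{eq:intersections}, the chords come in Morse--Bott nondegenerate families. Six consecutive values of $j$, of the same sign, give two circles and four isolated chords. After a small perturbation, they contribute eight generators to the Floer complex. Increasing $|j|$ by six amounts to following a chord by one orbit of \eqref{eq:action}, traversed positively or negatively according to the face. By \eqref{eq:weight}, this changes the degree by $\pm 2(6k-5)$, with a sign that depends only on the face. Hence, the degrees of the generators with $j \neq 0$ form sixteen one-sided arithmetic progressions, each with step size $2|6k-5|$. Each of them has at most $N/(2|6k-5|)$ terms in $[-N,N]$, up to an additive constant. This implies \eqref{eq:density}.
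\end{proof}

\begin{proof}[Proof of Proposition \ref{th:periods}]
By Lemma \ref{th:unit}, the period $d$ is positive and divides $2(6k-5)$. Since $\HW^*(L,L)$ is a nonzero unital module, $\SH^*(T[k]) \neq 0$. Multiplication by an invertible element of degree $d$ gives isomorphisms $\HW^i(L,L) \iso \HW^{i+d}(L,L)$ for all $i$. The left hand side of \eqref{eq:density} is therefore at least $2N/d - 1$. Letting $N \rightarrow \infty$ yields $d \geq |6k-5|/4$. If $\ell = 6k-5 \geq 11$ is prime, this excludes the divisors $1$ and $2$ of $2\ell$.
\end{proof}

\section{Nonstandard symplectic structures}

\subsection{Regrading\label{subsec:regrading}}
Fix a Legendrian representative of the meridian \eqref{eq:meridian}, still denoted by $K$. Let $f$ be the amount by which the framing from Section \ref{subsec:cusp} exceeds its contact framing. The gradings $\Omega_k$ and $\Omega_{k+1}$ differ by a generator of $H^1(T;\bZ)$. Hence, for a suitable orientation of $K$, its rotation number with respect to $\Omega_k$ is $r_0 - k$, where $r_0$ is a fixed integer.

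\begin{lemma} \label{th:regrading}
Attach a kinky handle to $T$ along $K$, as in Lemma \ref{th:kinky}. Then every grading of the resulting Weinstein domain restricts to $\Omega_k$ on $T$, where
\begin{equation} \label{eq:k}
k = r_0 + m_+ - m_-.
\end{equation}
The same holds if one attaches an ordinary Weinstein two-handle along $S_+^{m_+}S_-^{m_-}K$.
\end{lemma}

\begin{proof}
Suppose that the restriction is $\Omega_k$. In either case, the attaching circle of the two-handle has rotation number $r_0 - k + m_+ - m_-$. Since the grading extends over the handle, that number is zero.
\end{proof}

For a kinky handle with $j$ kinks, we have $m_+ + m_- = 2j-f-1$. The integers \eqref{eq:k} that can be obtained are therefore exactly those with
\begin{equation} \label{eq:range}
k \equiv r_0 + f + 1 \!\!\mod 2, \qquad |k - r_0| \leq 2j-f-1.
\end{equation}
The parity condition does not depend on $j$. It says that $6k-5$ lies in a fixed one of the residue classes $1$, $7$ modulo $12$. By Dirichlet's theorem, we can choose integers $k_0 < k_1 < k_2 < \cdots$ of that parity such that the numbers
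\begin{equation}
\ell_i = 6k_i - 5
\end{equation}
are all primes $\geq 11$. These choices will be kept fixed from now on.

\subsection{Infinite type constructions}
We now prove Theorem \ref{th:2}, and with it Theorem \ref{th:1}. After a Weinstein homotopy, $X$ is the completion of a domain obtained from the ball by attaching one-handles, and then two-handles along a Legendrian link. Replace each of those two-handles by a kinky handle with one kink, using Lemma \ref{th:kinky} with $f = -1$, $j = 1$ and $m_+ = m_- = 1$. Call the resulting Weinstein domain $N_0$ (for $X = \bR^4$, we just take the ball). This process does not change the rotation numbers or the homology classes of the attaching circles, so $c_1(N_0) = 0$. The ball has vanishing symplectic cohomology, so by Property \ref{th:handles},
\begin{equation} \label{eq:start}
\SH^*(N_0) = 0.
\end{equation}

We will construct compact smooth manifolds $N_0 \subset N_1 \subset \cdots$, each contained in the interior of the next one, and each with a framed link of tips in its boundary. For every $A \subset \{1,2,\dots\}$, there will be Weinstein domain structures $N_{i,A}$ on $N_i$, compatible with the inclusions, and depending only on $A \cap \{1,\dots,i\}$.

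Suppose that this has been done up to $N_{i-1}$. Attach a conical collar to it, long enough for the Liouville flow to need time one to cross it. Take a new copy $T_i$ of $T$, and join it to $N_{i-1}$ by a Weinstein one-handle. The feet of that handle should avoid all attaching regions. We place one of them in $\partial T_i$. The other one goes in the part of the boundary that lies over $\partial T_{i-1}$ if $i>1$, or over the boundary of the original ball if $i = 1$. Then attach kinky handles as in Lemma \ref{th:kinky}, along the following framed knots.

\begin{itemize} \itemsep.5em
\item All the tips in $\partial N_{i-1}$. Only finitely many Weinstein structures on $N_{i-1}$ are under consideration. We can therefore choose the numbers of kinks so large that the lemma applies to all of them. The signs of the zigzags are arbitrary.

\item The meridian $K \subset \partial T_i$. Here, we choose the number of kinks so large that both $k_0$ and $k_i$ satisfy \eqref{eq:range}. The signs of the zigzags are chosen so that \eqref{eq:k} equals $k_i$ if $i \in A$, and equals $k_0$ otherwise.
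\end{itemize}

Up to smooth isotopy, the framed attaching circles do not depend on $A$. All the resulting Weinstein domains can therefore be identified with a single smooth manifold $N_i \supset N_{i-1}$, in such a way that the new tips correspond. This completes the inductive step. Set
\begin{equation}
\tilde{X} = \bigcup_i N_i, \qquad \tilde{X}_A = \bigcup_i N_{i,A}.
\end{equation}
The collars ensure that the Liouville flow is complete. One can arrange that the Morse function on $N_i \setminus N_{i-1}$ takes values in $(i-1,i]$. Each $\tilde{X}_A$ is then a Weinstein manifold.

\begin{lemma} \label{th:topology}
$\tilde{X}$ is homeomorphic to $X$. The $\tilde{X}_A$ have vanishing first Chern class, and they are almost symplectomorphic to each other.
\end{lemma}

\begin{proof}
Take the union of the zero-handle and one-handles of $X$, and form its boundary connect sum with the infinite chain $T_1,T_2,\dots$. By construction, $\tilde{X}$ is the interior of the result of attaching Casson handles to this, along the framed attaching link of $X$ and the framed meridians of all the $T_i$. By Property \ref{th:freedman}, the homeomorphism type is unchanged if we use ordinary two-handles instead. Doing so turns each $T_i$ into a ball. A boundary connect sum with an infinite chain of balls does not change the interior of a manifold, so we recover $X$.

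Up to homotopy, $N_0$ is the wedge of $X$ with one circle for each tip, and $\tilde{X}$ is obtained from it by filling in those circles. Hence, restriction $H^2(\tilde{X};\bZ) \rightarrow H^2(N_0;\bZ)$ is an isomorphism. This shows that $c_1(\tilde{X}_A) = 0$. Since $\tilde{X}$ has the homotopy type of a two-complex, the homotopy classes of almost symplectic structures with the given orientation form a torsor over $H^2(\tilde{X};\bZ)$. Our structures all agree on $N_0$, so they are homotopic.
\end{proof}

By Lemma \ref{th:regrading}, every grading of $\tilde{X}_A$ restricts on $T_i$ to $\Omega_{k_i}$ if $i \in A$, and to $\Omega_{k_0}$ otherwise. The domain $N_{j,A}$ is obtained from the disjoint union of $N_0,T_1,\dots,T_j$ by attaching collars, one-handles, and two-handles along stabilized knots. By \eqref{eq:start}, Lemma \ref{th:period} and Proposition \ref{th:periods}, it follows that
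\begin{equation} \label{eq:upper}
\per(N_{j,A}) \;\text{ divides }\; 2\ell_0 \prod_{i \in A,\; i \leq j} \ell_i.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:2}]
In view of Lemma \ref{th:topology}, only the statements about embeddings remain to be proved. Let $\iota: \tilde{X}_A \rightarrow \tilde{X}_B$ be a symplectic embedding, and take some $i \in A$. By compactness, $\iota(T_i)$ lies in the interior of $N_{j,B}$ for some $j$.

The difference between the pullback of the Liouville form of $\tilde{X}_B$ and the Liouville form of $\tilde{X}_A$ is a closed one-form on the whole of $\tilde{X}_A$. The meridian generates $H_1(T_i)$, and bounds an immersed disc in $\tilde{X}_A$. Hence, our closed one-form is exact on $T_i$. Next, choose a grading of $\tilde{X}_B$. Its pullback is a grading of $\tilde{X}_A$, so it restricts to $\Omega_{k_i}$ on $T_i$. We have now checked that Property \ref{th:restriction} applies to
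\begin{equation}
\iota: T[k_i] \longrightarrow N_{j,B}.
\end{equation}
By Proposition \ref{th:periods} and Lemma \ref{th:period}, the prime $\ell_i$ divides $\per(N_{j,B})$. The primes $2,\ell_0,\ell_1,\dots$ are distinct, so \eqref{eq:upper} shows that $i \in B$. This proves that $A \subset B$.

In the same way, a symplectic embedding of $\tilde{X}_A$ into the standard $\bR^4$ would restrict to an exact embedding of $T_1$ into a large ball. That would produce a unital ring homomorphism from the zero ring to $\SH^*(T_1)$, contradicting Proposition \ref{th:periods}.
\end{proof}

\begin{remark}
The kinks on the meridian cannot be avoided. Suppose that some Legendrian representative of $K$ had $f \leq -1$. After stabilizing it as necessary, we could attach a Weinstein two-handle with the framing from Section \ref{subsec:cusp}. This would exhibit $T$ as a subdomain of a Weinstein domain with boundary $S^3$. Such a domain is deformation equivalent to the standard ball \cite{eliashberg, ce}, in contradiction to $\SH^*(T) \neq 0$. This is the point at which the construction leaves the standard smooth structure.
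\end{remark}

\subsection{Finite type constructions}
If one does not insist on a spherical boundary, the framing on the meridian can be lowered at will, and no kinks are needed.

\begin{proof}[Proof of Theorem \ref{th:3}]
Choose $m \equiv f+1$ mod $2$, positive and so large that $|k_i - r_0| \leq m$ for $1 \leq i \leq N$. For each such $i$, we can then write $m = m_+ + m_-$ with $m_\pm \geq 0$ and $k_i = r_0 + m_+ - m_-$. Let $W_i$ be the result of attaching a Weinstein two-handle to $T$ along $S_+^{m_+}S_-^{m_-}K$. The underlying smooth manifold depends only on $m$. Since $T$ has the homology of a circle, and $K$ normally generates its fundamental group, that manifold is contractible. Each $W_i$ has one more critical point than $T$.

By Lemmas \ref{th:period} and \ref{th:regrading}, and Proposition \ref{th:periods}, $\per(W_i)$ is $\ell_i$ or $2\ell_i$. A symplectomorphism between the completions of $W_i$ and $W_j$ is automatically exact and compatible with the gradings, by contractibility. It embeds $W_i$ into a domain which is deformation equivalent to $W_j$. Hence $\per(W_i)$ divides $\per(W_j)$, which forces $i = j$.
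\end{proof}

\subsection{A rigidity statement}
The remaining argument is topological. It uses the theorem of Gerstenhaber and Rothaus \cite{gr}, which says the following. Take $q$ equations in $q$ unknowns over the group $U(n)$, each given by a word in the unknowns and in elements of $U(n)$. If the matrix of exponent sums of the unknowns is nonsingular, the system has a solution in $U(n)$.

\begin{proof}[Proof of Theorem \ref{th:4}]
All handles of $X$ have index $\leq 2$. Hence, if $W'$ is a component of a regular sublevel set, $H_2(W')$ injects into $H_2(X) = 0$, with coefficients in any field. In particular, $H_1(W';\bZ)$ is torsion-free. The given domain $W$ is therefore acyclic, and its boundary $Y$ is a connected homology sphere.

Take any such $W'$ which contains $W$ in its interior, and set $C = W' \setminus \operatorname{int}(W)$. Up to homotopy, $C$ is obtained from $Y$ by attaching one-cells and two-cells. Moreover, $H_2(C,Y;\bQ) \iso H_2(W',W;\bQ) = 0$. This means that $\pi_1(C)$ is obtained from $\pi_1(Y)$ by adding generators and relations, such that the vectors of exponent sums of the new generators in the relations are linearly independent. Set enough of the new generators equal to $1$ to be left with a nonsingular square system. By the Gerstenhaber--Rothaus theorem, every unitary representation of $\pi_1(Y)$ then extends to $\pi_1(C)$. Fundamental groups of closed three-manifolds are residually finite, by \cite{hempel} and geometrization. It follows that $\pi_1(Y) \rightarrow \pi_1(C)$ is injective. Passing to the union over all $W'$, we find that
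\begin{equation} \label{eq:injective}
\pi_1(Y) \longrightarrow \pi_1(X \setminus \operatorname{int}(W)) \;\text{ is injective.}
\end{equation}

On the other hand, let $W''$ be a regular sublevel set which is so large that it contains a round ball in $X \approx \bR^4$, which in turn contains $W$ in its interior. Then every loop outside $W''$ is contractible outside $W$. Turning the handles upside down shows that $X \setminus \operatorname{int}(W)$ is obtained from $X \setminus \operatorname{int}(W'')$ by attaching handles of index $\geq 2$. The inclusion of the second space into the first one is therefore both trivial and surjective on fundamental groups. Hence $X \setminus \operatorname{int}(W)$ is simply connected, and by \eqref{eq:injective}, so is $Y$. By the Poincar\'e conjecture, $Y \iso S^3$. A Weinstein domain with that boundary is deformation equivalent to the standard ball \cite{eliashberg}, \cite[Chapter 16]{ce}.

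Now suppose that such sublevel sets exhaust $X$. The Liouville flow embeds their completions into $X$. Hence, every compact subset of $X$ lies in the image of a symplectic embedding of the standard $\bR^4$. Inductively, choose such embeddings $e_i$, and closed round balls $B_i \subset \bR^4$ centred at the origin, as follows. Given $e_i$ and $B_i$, take $e_{i+1}$ with image containing $e_i(B_i)$ and the $i$-th member of an exhaustion of $X$ by compact subsets. By the extension after restriction principle \cite{schlenk}, we may precompose $e_{i+1}$ with a symplectomorphism of $\bR^4$ so that it agrees with $e_i$ on $B_i$. Then take $B_{i+1} \supset B_i$ of radius at least $i$, and so large that its image contains the $i$-th compact subset. The $e_i$ fit together to form a symplectomorphism $\bR^4 \rightarrow X$.
\end{proof}

\end{document}
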